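\documentclass[a4paper,11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\In}{\mathrm{In}}
\newcommand{\Out}{\mathrm{Out}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{{\bf Nearly perfect matchings in simple hypergraphs\\ via sub-isotropic rounding}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Alon, Kim and Spencer proved in 1997 that every simple $k$-uniform $D$-regular hypergraph on $n$ vertices has a matching that misses at most $nD^{-1/(k-1)+o(1)}$ vertices, and asked whether this is tight. We improve the bound to $nD^{-1/(k-2)+o(1)}$ for every $k\ge 3$. For $k=3$, the case in which their question was still open, the new bound is $nD^{-1+o(1)}$ and its exponent is optimal. The proof runs the R\"odl nibble with Bansal's sub-isotropic rounding in place of independent sampling, and then uses the same procedure to pack long alternating paths.
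\end{abstract}

\section{Introduction}

Many problems about designs, Latin squares and packings ask for a large matching in a regular hypergraph. In the basic case the hypergraph is $k$-uniform, $D$-regular and \emph{simple}, meaning that two edges share at most one vertex. Giving each edge weight $1/D$ yields a fractional perfect matching, and one wants to know how many vertices must be left uncovered in rounding it. There are two main tools.

{\bf The Nibble.} R\"odl's method \cite{Rod85,FR85,PS89} builds the matching in small random bites, so that the uncovered vertices always resemble a random set. A random set of density $q$ induces degrees of about $Dq^{k-1}$, so the process stalls near $q=D^{-1/(k-1)}$. Alon, Kim and Spencer \cite{AKS97} showed that it does get this far. They obtained $O(nD^{-1/(k-1)})$ uncovered vertices for $k>3$ and $O(nD^{-1/2}\log^{3/2}D)$ for $k=3$, and asked whether this is tight.

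{\bf Augmentation.} Once no edge can be added, one can still remove a few matching edges and put in a larger number of new ones. This has been very successful for Latin squares and Steiner triple systems, where every relevant pair of vertices lies in an edge. In a general regular hypergraph it is much harder to ensure that enough such exchanges exist.

\subsection{Our Results}

We show that augmentation works far below the point where the nibble stalls, with no assumption other than regularity.

\begin{theorem}\label{thm:main}
For every $k\ge3$ and $\eps>0$ there is a $D_0$ such that for $D\ge D_0$, every simple $k$-uniform $D$-regular hypergraph on $n$ vertices has a matching covering all but at most $nD^{-1/(k-2)+\eps}$ vertices.
\end{theorem}

No relation between $n$ and $D$ is assumed. For $k=3$ the bound is $nD^{-1+\eps}$, and the example in Appendix \ref{a:tight} forces $n/(2D+1)$ uncovered vertices. So the theorem determines the correct exponent for triple systems. Taking rows, columns and symbols as vertices gives the following.

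\begin{corollary}
Suppose that in a partial Latin square of order $m$ every row, column and symbol is used exactly $D$ times. Then there is a partial transversal of size $(1-D^{-1+o(1)})m$.
\end{corollary}

\subsection{Comparison with Earlier Approaches}

Kostochka and R\"odl \cite{KR98}, Vu \cite{Vu00}, and Gould and Kelly \cite{GK25} extended the nibble bound to larger codegrees. For simple hypergraphs these results keep the exponent $1/(k-1)$.

The closest work to ours is by Kang, K\"uhn, Methuku and Osthus \cite{KKMO23}. They followed the nibble by a packing of \emph{augmenting stars}, and for $k>3$ improved the exponent to $1/(k-1)+\Theta(k^{-3})$. Our gain over $1/(k-1)$ is $1/((k-1)(k-2))$. For $k=3$ we know of no earlier improvement of the exponent $1/2$ for general simple hypergraphs.

Much sharper bounds hold for special triple systems. Hatami and Shor \cite{HS08} obtained $O(\log^2n)$ uncovered vertices for Latin squares. Keevash, Pokrovskiy, Sudakov and Yepremyan \cite{KPSY22} obtained $O(\log n/\log\log n)$ for Latin squares and Steiner triple systems, and Montgomery \cite{Mon23} obtained $O(1)$. These arguments need degree linear in $n$ and a pseudorandom set of covered pairs. We take from \cite{KPSY22,KKMO23} the idea of switching along a matching that was itself produced at random.

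\subsection{Overview of Techniques}

Let $k=3$ and suppose that the uncovered vertices have density $q<D^{-1/2}$. Consider an alternating path with $\ell+1$ new edges and $\ell$ matching edges. Switching along it covers $\ell+3$ vertices and frees $\ell$ others. If everything looks random, an uncovered vertex lies on about $Dq^2(Dq)^\ell$ such paths. For large $\ell$ this number stays large until $q$ is nearly $1/D$. A nearly perfect packing of such paths reduces $q$ by a constant factor, so we would like to repeat this $O(\log D)$ times.

To count paths in the next round we need several independent sets of uncovered vertices. We get them by dividing the work among independent \emph{workers}. However, each worker's share must be balanced much better than a random set is. Suppose, for example, that a component is tripartite with $D$ vertices in each part. A random set of density $q$ has an imbalance of order $\sqrt{qD}$ between the parts, and no switching can remove it. We can afford only $D^{o(1)}$.

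There are few directions in which balance matters. The random walk matrix $P$ of the hypergraph satisfies $\mathrm{tr}(P^2)=O(n/D)$, so only $O(n/D)$ of its eigenvalues are large. This is the setting of Bansal's theorem \cite{Ban19}: if the linear constraints to be preserved are fewer than the variables by a constant factor, then one can preserve them and still round with almost the covariance and concentration of independent sampling.

In Sections \ref{s:alg} and \ref{s:analysis} we turn this into a nibble whose output has exact marginals, small covariance and almost no error in the important directions. In Section \ref{s:app} we use it both to find the first matching and to pack the paths. The packing is analyzed through second moments alone, which is why the result does not depend on $n$.

\section{Technical Preliminaries}

Throughout, $k$ and $\ell$ are constants and $D$ is large. The notation $\tO(\cdot)$ hides a power of $\log D$. When it occurs in both the hypothesis and the conclusion of a statement, the second power may depend on the first. We write $y_+$ and $y_-$ for the positive and negative parts of a vector, and $N$ for the vertex--edge incidence matrix of a hypergraph. For edge weights $z$, the \emph{load} of $v$ is $(Nz)_v$. The \emph{codegree} $z(u,v)$ of distinct vertices is the total weight of the edges containing both.

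\subsection{Sub-isotropic rounding}

In iterated rounding a variable is \emph{alive} while it lies strictly between $0$ and $1$. At each step the algorithm specifies linear constraints that the next update of the alive variables must preserve. We use the case of slack $1/4$ of Bansal's main theorem, together with the defining property of his walk, whose steps come from \cite{BG17}.

\begin{theorem}[\cite{Ban19}]\label{thm:bansal}
Let $x\in[0,1]^m$, and suppose that the number of constraints is always at most $3/4$ of the number of alive variables. Then there is a martingale in $[0,1]^m$ that starts at $x$, obeys the constraints, and ends at some $X\in\{0,1\}^m$, with the following properties.
\begin{enumerate}
\item[(i)] Given the past, the covariance matrix $U$ of each step satisfies $U\preceq O(1)\diag(U)$.\footnote{Steps must be shortened near the boundary of the cube. To keep the covariance proportional to $\sum_iu_iu_i^T$, move by $\pm t_iu_i$ with probability proportional to $t_i^{-2}$, where $t_i$ is the largest admissible step size along $\pm u_i$.}
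\item[(ii)] $\Pr[\,|a\cdot(X-x)|\ge t\,]\le 2\exp\big(-\Omega\big(t^2/(\sum_ia_i^2x_i+t\|a\|_\infty)\big)\big)$ for all $a\in\R^m$ and $t>0$.
\end{enumerate}
\end{theorem}

Summing (i) over the steps shows that the displacement from a point $x'$ of the walk to any later stopping time has covariance at most $O(1)\diag(x')$. We use the word sub-isotropic for this form of the bound.

\begin{definition}
A non-negative random vector $X$ is \emph{$\beta$-sub-isotropic} if $\Cov(X)\preceq\beta\diag(\E X)$. It is \emph{sub-isotropic} if this holds with $\beta=\tO(1)$.
\end{definition}

Sums of independent sub-isotropic vectors are sub-isotropic. By Cauchy--Schwarz, so are their images under non-negative matrices with column sums $O(1)$.

\subsection{Smoothing matrices and tests}

\begin{definition}
A matrix is \emph{bounded} if its columns have $\ell_1$ norm $\tO(1)$. It is \emph{smoothing} if moreover it has $n$ rows and its entries are $\tO(1/D)$ in absolute value. A \emph{test} is a product $KK'$ of two smoothing matrices.
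\end{definition}

Every test is smoothing. Multiplying a smoothing matrix or a test on the right by a bounded matrix gives a matrix of the same kind. The columns of a smoothing matrix $K$ have squared length $\tO(1/D)$, so for sub-isotropic $X$,
\begin{equation}\label{eq:once}
\E\|K(X-\E X)\|_2^2\le\tO(\|\E X\|_1/D).
\end{equation}
We will often pass to $\ell_1$ norms using that, for a random $y\in\R^n$,
\begin{equation}\label{eq:cs}
\E\|y\|_2^2\le W/D\quad\Longrightarrow\quad \E\|y\|_1\le\sqrt{nW/D}\le n/D+W.
\end{equation}
For tests, the slack in Theorem \ref{thm:bansal} gives much more than \eqref{eq:once}. We protect the top singular directions, a familiar device in algorithmic discrepancy (see e.g.\ \cite{Lar19}).

\begin{lemma}\label{lem:tests}
Suppose that the number of constraints is always at most half the number of alive variables, and let $\tO(1)$ tests be given. Then Theorem \ref{thm:bansal} holds with the additional guarantee $\E\|A(X-x)\|_1\le\tO(n/D)$ for each given test $A$.
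\end{lemma}

\begin{proof}
Stack the right factors $K'$ of all the tests into one matrix $Q$. It has $n'=\tO(n)$ rows, and its columns have squared length at most $a^2=\tO(1/D)$. While at least $4n'$ variables are alive we add all rows of $Q$ as constraints, and no test incurs any error.

After that we work in phases. A phase that starts with $m'$ alive variables ends when at most $m'/2$ remain. Restricted to these $m'$ columns, $Q$ has at most $m'/8$ singular values above $\sqrt8a$. We add the corresponding right singular vectors as constraints, which leaves slack $1/4$. Let $\Pi$ be the projection onto their orthogonal complement. The displacement $y$ during the phase satisfies $y=\Pi y$ and $\Cov(y)\preceq O(1)I$. Hence, for $A=KK'$,
\[
\E\|Ay\|_2^2\le O(1)\|KK'\Pi\|_F^2\le O(a^2)\|K\|_F^2=\tO(n/D^2).
\]
After $O(\log D)$ phases at most $n/D$ variables are alive, and we stop adding constraints. The rest of the walk contributes squared error $(n/D)\cdot\tO(1/D)$. Now apply \eqref{eq:cs} and sum.
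\end{proof}

Finally, the mean of a random multiset can be adjusted at little cost.

\begin{lemma}\label{lem:reset}
Let $Y\in\Z^n$ be $\beta$-sub-isotropic, where $\beta=\tO(1)$. Let $\rho\ge0$ and $d=\|\E Y-\rho\|_1$. Then $Y$ can be randomly modified to a $(\beta+1)$-sub-isotropic integer vector $U$ with $\E U=\rho$ and $\E\|U-Y\|_1=d$, so that for every smoothing $A$,
\[
\E\|A(U-\rho)\|_1\le\E\|A(Y-\E Y)\|_1+\tO\big(\sqrt{nd/D}\big).
\]
\end{lemma}

\begin{proof}
Where $\E Y_v>\rho_v$, keep each unit independently with probability $\rho_v/\E Y_v$. Elsewhere add an independent Poisson variable with mean $\rho_v-\E Y_v$. By the law of total variance, the kept, deleted and added vectors are all $(\beta+1)$-sub-isotropic. Apply \eqref{eq:once} and \eqref{eq:cs} to the last two.
\end{proof}

\section{Rounding Algorithm}\label{s:alg}

The following theorem works in the same range as the usual nibble, but says much more about the distribution of the output. Here $n$ and $D$ are just parameters.

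\begin{theorem}\label{thm:nibble}
For every $R\ge3$ there is a constant $C$ with the following property. Let $1/D\le\delta\le1/2$, and let $z\ge0$ be weights on an $R$-uniform hypergraph, possibly with parallel edges. Suppose that all loads are at most $1-\delta$ and all codegrees are at most $\kappa=\delta^{R-1}/\log^CD$. Given $\tO(1)$ tests, there is a sub-isotropic integer vector $X$ with $\E X=z$ such that
\[
\E\|(NX-\one)_+\|_1\le\frac{\|z\|_1}{D}
\qquad\text{and}\qquad
\E\|A(X-z)\|_1\le\tO\Big(\frac{n+\|z\|_1}{D}+\sum_{u\ne v}z(u,v)^2\Big)
\]
for each given test $A$. The sub-isotropy parameter depends only on $R$ and $D$.
\end{theorem}

We first handle a single bite, where all loads are small.

\begin{lemma}\label{lem:bite}
Let $\theta=2^{-4R^2}$, and let $w$ be weights on an $R$-uniform hypergraph with loads at most $\theta$. Given $\tO(1)$ tests, there is an $O(1)$-sub-isotropic random matching $X$ with $\E X=w$ and $\E\|A(X-w)\|_1\le\tO(n/D)$ for each given test. Moreover, for every vector $c$ indexed by the vertices,
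\begin{equation}\label{eq:tail}
\Pr\big[\,|c\cdot N(X-w)|>t\|c\|_2\,\big]\le O(e^{-\Omega(t)}).
\end{equation}
\end{lemma}

\begin{proof}
Round $w/\theta$ by Lemma \ref{lem:tests}. As in \cite{BF81}, we preserve the load of every vertex that lies in more than $2R$ alive edges. There are at most half as many such vertices as alive edges. The resulting hypergraph has degrees at most $2R+1$, so each of its edges meets at most $2R^2$ others. We can therefore split the intersecting pairs of edges into $4R^2$ classes, so that no edge occurs in two pairs of the same class.

For each class in turn, give every surviving edge the value $1/2$ and round by Lemma \ref{lem:tests} again. This time we preserve the sum on each surviving pair of the class, so exactly one edge of each such pair survives. The final result is a matching with mean $2^{-4R^2}w/\theta=w$.

The vector $X-w$ is a sum of $O(1)$ martingale differences, one from each rounding. This gives the bounds on the covariance and the tests. In each rounding the fractional point $x$ has loads $O(1)$, so $a=N^Tc$ satisfies $\sum_ga_g^2x_g=O(\|c\|_2^2)$ and $\|a\|_\infty=O(\|c\|_2)$. So \eqref{eq:tail} follows from Theorem \ref{thm:bansal}(ii).
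\end{proof}

After each bite we rescale the surviving weights so that they form a martingale, as in Johansson's work \cite{Joh96}. Since our bites are not independent samples, we need this update to be \emph{linear} in the bite. We arrange this by making each later edge meet the region of the current bite in at most one vertex.

{\bf Schedule.} Let $\alpha=\theta/4$ and $\lambda_b=(1-\alpha)^{b-1}$. Let $m=O(\log D)$ be least with $\lambda_{m+1}\le\delta$, and put $\pi_b=\alpha\lambda_b/(1-\lambda_{m+1})$. For $b\in[m]$ we have $\lambda_b>\delta$ and $(1-\delta)\pi_b\le\alpha\lambda_b$, and these $\pi_b$ sum to $1$.

Take a prime $p_0\ge\max(m,R)$ with $p_0=O(\log D)$, and let $\Gamma=[R]\times\Z_{p_0}$. A \emph{line of slope} $b\in[m]$ is a set $\{(i,a+ib):i\in[R]\}$. The lines of each slope partition $\Gamma$, and two lines share at most one point.

{\bf Algorithm.} Give every vertex an independent uniform \emph{mark} in $\Gamma$, and let $F=|\Gamma|^{R-1}/(R-1)!=\tO(1)$. If the marks of an edge $g$ form a line of slope $b$, then $g$ is \emph{pending} on that line with weight $w_g=w_g^0=F\pi_bz_g$. Otherwise $w^0_g=0$. Every vertex starts with capacity $r_v=1$.

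For a vertex $v$ not yet covered, let $h_{v,b}$ be $r_v$ times the current load at $v$ from pending edges of slope $b$. Process the $mp_0$ lines in order of increasing slope.

{\bf Iteration for a line.}
\begin{enumerate}
\item For every $v$ that violates
\begin{equation}\label{eq:cap}
h_{v,b}\le\alpha\lambda_b+\alpha\delta/m
\end{equation}
for some $b$, \emph{retire} all pending edges at $v$. Retired edges keep their current weights from then on.
\item Let $l_v$ be the load at $v$ from the edges pending on this line. Round these edges to a matching by Lemma \ref{lem:bite}, with tests specified in Section \ref{s:analysis}. They are then no longer pending.
\item If $v$ has just been covered, set the weights of its pending edges to $0$. Otherwise divide them by $1-l_v$, and multiply $r_v$ by $1-l_v$.
\end{enumerate}
At the end, round each retired weight independently to a neighbouring integer, preserving its mean. The output $X$ is the sum of this vector and all the matchings from step 2.

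\section{Algorithm Analysis}\label{s:analysis}

We first check that step 2 is possible. When the line of slope $b$ through the mark of $v$ is processed, $r_v$ drops by $h_{v,b}$. So until then, \eqref{eq:cap} gives
\begin{equation}\label{eq:r}
r_v\ge1-\sum_{b'<b}\alpha\lambda_{b'}-\alpha\delta\ge\lambda_b/2.
\end{equation}
Hence $l_v=h_{v,b}/r_v\le4\alpha=\theta$. The right-hand sides of \eqref{eq:cap} sum to at most $1$, so after step 1 the total pending load at each vertex is at most $1$. By step 3, the matchings from different iterations are vertex-disjoint.

Given the mark of any one vertex of $g$, the edge $g$ gets slope $b$ with probability $1/F$. Therefore
\begin{equation}\label{eq:marks}
\E[w_g^0\mid\text{the mark of any one vertex}]=z_g.
\end{equation}

\begin{claim}\label{cl:retire}
The expected total retired weight is at most $\|z\|_1/(RD)$.
\end{claim}

\begin{proof}
Fix $v$ and $b$. Given the mark of $v$, the initial value of $h_{v,b}$ has mean at most $(1-\delta)\pi_b\le\alpha\lambda_b$. Changing the mark of another vertex $u$ changes it by at most $Fz(u,v)$, and $\sum_uz(u,v)^2\le R\kappa\le R\delta^2/\log^CD$.

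Retirements only decrease $h_{v,b}$. An iteration for an earlier line through the mark of $v$ either covers $v$ or leaves $h_{v,b}$ unchanged. For any other line, $h_{v,b}$ changes by an expression of the form in \eqref{eq:tail}. Its coefficient $|c_u|$ is at most $2r_v$ times the codegree of $u$ and $v$ among pending edges of slope $b$. A pending edge has weight $0$ or $w^0_g/\prod_{x\in g}r_x$, so \eqref{eq:r} gives $|c_u|\le\tO(\kappa\lambda_b^{2-R})$. Also $\|c\|_1=O(\lambda_b)$ by \eqref{eq:cap}. Thus
\[
\|c\|_2^2\le\tO(\kappa\lambda_b^{3-R})\le\tO(\delta^2)/\log^CD,
\]
where the hidden factor does not depend on $C$.

Take $C$ large. By the bounded differences inequality and \eqref{eq:tail}, with probability at least $1-D^{-R-2}$ the initial deviation and all later increases are at most $\alpha\delta/(m(mp_0+1))$ each, for every $b$. In that case $v$ never violates \eqref{eq:cap}. An edge $g$ is therefore retired with probability at most $RD^{-R-2}$, and by \eqref{eq:r} its weight is then at most $F(2D)^Rz_g$.
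\end{proof}

Only retired edges can make $NX$ exceed $\one$, so the first inequality of Theorem \ref{thm:nibble} follows. For the other assertions, consider the vector consisting of the chosen edges, the pending weights and the retired weights. It starts at $z$, before the marks are drawn, and ends at $X$. We show that it is a martingale and bound its $\tO(1)$ increments.

{\bf Marking.} By \eqref{eq:marks} we have $\E w^0=z$, and $w_g^0$ and $w_{g'}^0$ are uncorrelated unless $|g\cap g'|\ge2$. In that case their covariance is at most $F^2z_gz_{g'}$ in absolute value. For fixed $g$, these edges $g'$ have total weight at most $R^2\kappa$. Hence $\Cov(w^0)\preceq\tO(1)\diag(z)$, and $\E\|A(w^0-z)\|_2^2\le\tO(\sum_{u\neq v} z(u,v)^2/D)$.

{\bf An iteration.} Let $y$ be the rounding error in step 2. Every other pending edge has at most one vertex whose mark is on the current line. So the increment is exactly $Ty$, where the column of $T$ for an edge $e$ of the line is
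\[
\one_e-\sum_{v\in e}\ \sum_{g\ni v}\frac{w_g}{1-l_v}\,\one_g ,
\]
and $g$ ranges over the other pending edges. This column has $\ell_1$ norm at most $R+1$. We give Lemma \ref{lem:bite} the tests $AT$, and obtain $\E\|ATy\|_1\le\tO(n/D)$. Moreover $\sum_ew_e|T_{ge}|\le w_g$ for every $g$. So, by Cauchy--Schwarz, the conditional variance of $f\cdot Ty$ is at most
\[
O(1)\sum_ew_e\sum_g|T_{ge}|f_g^2\le O(1)\sum_gw_gf_g^2 .
\]
The expectation of this is $O(\sum_gz_gf_g^2)$.

{\bf The final rounding.} Its covariance is at most $\diag(z)$. By Claim \ref{cl:retire}, it contributes squared error $\tO(\|z\|_1/D^2)$ to a test.

Summing the increments and using \eqref{eq:cs} completes the proof of Theorem \ref{thm:nibble}.

\section{Application to Nearly Perfect Matchings}\label{s:app}

Let $H=(V,E)$ be as in Theorem \ref{thm:main}. Fix an integer $\ell\ge\max(2,2/\eps)$, and put
\[
s=\ell(k-2)+k,\qquad \gamma=\frac1{2ks},\qquad \tau=D^{-1/(k-2)},\qquad q_*=\tau^{1-1/\ell}.
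\]
We will construct a random vector $M\in\Z^E$ with
\begin{equation}\label{eq:goal}
\E\big[\|\one-NM\|_1+\|M_-\|_1\big]\le\tO(q_*n).
\end{equation}
This suffices. For some outcome, $\Delta=\|\one-NM_+\|_1$ is $\tO(q_*n)$. Deleting at most $\Delta$ edges from the multiset $M_+$ then leaves a matching that misses at most $(k+1)\Delta$ vertices. In particular we may occasionally cover a vertex twice or remove an edge that is absent, provided that we count these errors.

\subsection{Rounding with random supplies}

We begin with an abstract setting. There is a finite set of objects $g$, and there are $R\ge3$ \emph{slots}, each of which is a \emph{token slot} or an \emph{edge slot}. Every object has a label $g_i$ in slot $i$, and slot $i$ has a \emph{supply} vector $\rho_i\ge0$ indexed by its labels. The objects have weights $\mu_g\ge0$, with $\mu_g=0$ unless all $\rho_i(g_i)$ are positive.

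For a non-empty set $J$ of slots and labels $a=(a_i)_{i\in J}$, let $\mu(a)$ be the weight of the objects with these labels. Put $\rho_J(a)=\prod_{i\in J}\rho_i(a_i)$ and $r_J(a)=\mu(a)/\rho_J(a)$. Sums over $a$ omit the terms with $\rho_J(a)=0$. Define the \emph{congestion}
\[
\Phi(\mu)=\sum_{J\ne\emptyset}\sum_a\rho_J(a)\,\big(r_J(a)-c_J\big)_+^2 ,
\]
where $c_J=1-\gamma/2$ if $J$ is a single token slot, and $c_J=0$ otherwise. In the second case the inner sum is $\sum_a\mu(a)r_J(a)$.

Let $Z_i$, for $i\in I$, be independent sub-isotropic vectors with means $\rho_i$. To \emph{sample} the slots in $I$ means to replace each such $\rho_i$ by $Z_i$, and $\mu$ by
\[
\mu'_g=\mu_g\prod_{i\in I}\frac{Z_i(g_i)}{\rho_i(g_i)}=\sum_{J\subseteq I}\mu^J_g,
\qquad\text{where}\qquad
\mu_g^J=\mu_g\prod_{i\in J}\Big(\frac{Z_i(g_i)}{\rho_i(g_i)}-1\Big).
\]
This is the Hoeffding decomposition of $\mu'$, and $\E\mu'=\mu^\emptyset=\mu$.

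\begin{lemma}\label{lem:sample}
For non-empty $J\subseteq I$ and any vectors $f_g$,
\begin{equation}\label{eq:tensor}
\E\Big\|\sum_g\mu^J_gf_g\Big\|_2^2\le\tO(1)\sum_a\frac1{\rho_J(a)}\Big\|\sum_{g:\,g_J=a}\mu_gf_g\Big\|_2^2 .
\end{equation}
Moreover $\E\Phi(\mu')\le\tO(\Phi(\mu))$, where $\Phi(\mu')$ refers to the new supplies.
\end{lemma}

\begin{proof}
The vectors $Z_i/\rho_i-1$ are independent and centred, with covariances at most $\tO(1)\diag(1/\rho_i)$. The covariance of their tensor product is the tensor product of their covariances. This gives \eqref{eq:tensor}.

Now let $J$ be any non-empty set of slots. The factors $Z_i$ with $i\in J$ cancel in the new ratio, so
\[
r'_J(a)=r_J(a)+\sum_{\emptyset\ne J'\subseteq I\setminus J}\mu^{J'}(a)/\rho_J(a).
\]
This expression is independent of $\rho'_J(a)$, whose mean is $\rho_J(a)$. By \eqref{eq:tensor},
\[
\E\sum_a\rho'_J(a)\big(r'_J(a)-r_J(a)\big)^2\le\tO(1)\sum_{J'}\sum_{a,a'}\frac{\mu(a,a')^2}{\rho_{J\cup J'}(a,a')}\le\tO(\Phi(\mu)),
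\]
since $|J\cup J'|\ge2$. Finally use $(r'-c)_+^2\le2(r-c)_+^2+2(r'-r)^2$.
\end{proof}

\begin{lemma}\label{lem:execute}
Suppose that each token slot has a fixed integer supply $Z_i=\rho_i$, and that the edge slots have independent sub-isotropic integer vectors $Z_i$ with means $\rho_i$. Let $W=\Phi(\mu)+(n+\|\mu\|_1)/D$, and let $\tO(1)$ tests be given. Then one can generate from the $Z_i$ a sub-isotropic integer vector $X$ with $\E X=\mu$ such that
\[
\E\sum_i\sum_a\Big(\sum_{g:\,g_i=a}X_g-Z_i(a)\Big)_+\le\tO(W)
\qquad\text{and}\qquad \E\|A(X-\mu)\|_1\le\tO(W)
\]
for each given test. The sub-isotropy parameter does not depend on $\mu$ or on the token supplies.
\end{lemma}

We call the double sum in this lemma the \emph{overuse}.

\begin{proof}
Set aside the objects $g$ with $r_J(g_J)>1$ for some set $J$ of edge slots. Their weight is at most $\Phi(\mu)$. Let $\bar\mu$ be the remaining weights, and sample the edge slots to get $\bar\mu'$. By \eqref{eq:tensor} and Cauchy--Schwarz, $\bar\mu'$ is sub-isotropic. Taking the $f_g$ in \eqref{eq:tensor} to be the columns of $A$ gives $\E\|A(\bar\mu'-\bar\mu)\|_2^2\le\tO(\Phi(\mu)/D)$.

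Let $\kappa$ be as in Theorem \ref{thm:nibble} for $\delta=\gamma/4$. Next set aside the objects for which some new ratio exceeds $1-\gamma/4$ with $|J|=1$, or exceeds $\kappa$ with $|J|=2$. Their weight is $\tO(\Phi(\bar\mu'))$, which has expectation $\tO(\Phi(\mu))$.

Form a hypergraph with $Z_i(a)$ vertices for each label $a$ of each slot $i$. Divide the weight of every remaining object $g$ equally among the $\prod_iZ_i(g_i)$ corresponding edges. The loads and codegrees of this hypergraph are at most the ratios for $|J|=1$ and $|J|=2$ respectively. The squares of its codegrees sum to $O(\Phi(\bar\mu'))$. Round it by Theorem \ref{thm:nibble}, and add an independent rounding of all the weights set aside.

The set-aside weights contribute $\tO(W)$ to the overuse, and also to each test since tests are bounded. The other bounds come from Theorem \ref{thm:nibble}, from \eqref{eq:cs}, and from the law of total variance.
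\end{proof}

\subsection{The partition and the first matching}

The procedure will have at most $T=O(\log D)$ rounds. We split $V$ into $1/p=3(T+1)s(\ell+k-1)$ \emph{groups}. A third of the groups have sign $+1$, a third have sign $-1$, and a third have sign $0$. Let $\chi(v)$ be the sign of the group of $v$.

Each group will get its own random matching. There will be two separate processes. The $+$ process uses the matchings of the negative groups to cover the vertices left over in the positive groups, and the $-$ process does the reverse. In this way the matchings that a process uses are independent of its input. The vertices left over in the neutral groups are shared so as to balance both inputs.

For $u\in e\in E$, define
\[
F_\pm(e,u)=\frac{1\pm\chi(u)}2\Big(1-\frac{\one[e\text{ lies in one group}]}{p^{k-1}}\Big)\ \pm\ \frac32\,\one[\chi(u)=0]\sum_{x\in e\setminus\{u\}}\chi(x),
\]
and let $\xi_\pm(u)=\frac1D\sum_{e\ni u}F_\pm(e,u)$. For groups $S_1,\dots,S_{k-1}$, not necessarily distinct, let $Q(w,u)$ be the number of ordered edges $(u,w_1,\dots,w_{k-1})$ with $w_i\in S_i$ and $w_1=w$, divided by $(k-1)!\,Dp^{k-1}$.

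\begin{lemma}\label{lem:partition}
There is a partition such that every such matrix $Q$ has all column sums $1\pm\omega$, where $\omega=p^{1-k}D^{-1/2}\log D$, and satisfies $\|Q\xi_\pm\|_1\le\tO(n/D)$.
\end{lemma}

\begin{proof}
Put the vertices into groups independently and uniformly. Then $F_\pm(e,u)$ has mean zero given the group of any one vertex. Given the group of $u$, both terms have mean zero. Given the group of another $x\in e$, they have means $\mp\chi(x)/2$ and $\pm\chi(x)/2$.

The entry $(Q\xi_\pm)(w)$ is a sum over $O(D^2)$ triples $(e,u,e')$ with $w\in e$, $u\in e\setminus\{w\}$ and $u\in e'$. Each term has size $\tO(D^{-2})$. It is the product of $F_\pm(e',u)$ and a function of the groups of $e\setminus\{u\}$. The terms with $e'=e$ contribute $\tO(1/D)$.

In the other terms $e\cap e'=\{u\}$. The product of two of them, for $(e,u,e')$ and $(f,v,f')$, therefore has mean zero unless $f'$ has two vertices in $e\cup e'$. As $H$ is simple, this leaves $O(1)$ choices of $(f,v,f')$ for each $(e,u,e')$. Hence $\E(Q\xi_\pm)(w)^2=\tO(D^{-2})$, and $\E\|Q\xi_\pm\|_1=\tO(n/D)$.

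The sum of column $u$ is an average of $D$ independent variables. By Hoeffding's inequality, the event that it lies outside $1\pm\omega$ for some $Q$ has probability at most $D^{-10}$. This event shares variables with $O(D^2)$ other such events. So the algorithm of Moser and Tardos \cite{MT10} removes all these events after $O(nD^{-10})$ resamplings in expectation. Each resampling changes $\|Q\xi_\pm\|_1$ by $\tO(D^3)$. Summing over the $\tO(1)$ matrices $Q$ proves the lemma.
\end{proof}

Fix this partition. Note that $\|\xi_\pm\|_\infty=O(\omega)$. A \emph{step function} is a non-negative function on $V$ that is constant on each group. Its \emph{average} is the mean of its $1/p$ values.

{\bf The first matching.} Let $\delta_0=D^{-1/(k-1)}\log^{C'}D$ for a large constant $C'$. Then $\omega=o(\delta_0)$, and since $k\ge3$,
\begin{equation}\label{eq:small}
1/D,\quad \omega\delta_0,\quad \delta_0^2\quad\text{are all}\quad \tO(\tau).
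\end{equation}
For each group $S$, let $z^S$ give weight $(1-\delta_0)/(Dp^{k-1})$ to every edge inside $S$. Theorem \ref{thm:nibble} applies with $\delta=\delta_0/2$. Apply it independently in all groups, with tests specified below, to get vectors $X^S$. Initially $M=\sum_SX^S$.

Let $L=\one-NM$. Then $\E L_v=\delta_0+O(\omega)$ and $\E\|L_-\|_1\le n/D$. We place a \emph{token} at each vertex with $L_v=1$. In general, tokens will stand for the vertices that remain to be covered.

\subsection{Switches}

A \emph{shape} is a $k$-uniform hypertree whose edges have signs, with each vertex in at most one edge of each sign. A vertex is an \emph{input} if it lies only in a positive edge, an \emph{output} if it lies only in a negative edge, and a \emph{joint} otherwise. We use two shapes.
\begin{itemize}
\item The \emph{chain} is a path of $2\ell+1$ edges with alternating signs, whose end edges are positive. It has $s$ inputs and $s-k$ outputs.
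\item The \emph{star} has one positive edge, with a negative edge attached at $k-1$ of its vertices. It has one input and $(k-1)^2$ outputs.
\end{itemize}
Chains reduce the number of tokens. Stars turn the few tokens missed by the chains into new random ones.

A \emph{switch} is a map $g$ from the vertices of a shape to $V$ that sends each edge onto an edge of $H$, together with a \emph{tag} in $[s]$. It need not be injective. To \emph{execute} it, add the images of its positive edges to $M$ and subtract the images of its negative edges. Let $\In$ and $\Out$ be the matrices that send a switch to its multisets of inputs and outputs. Executing a multiset $X$ of switches changes $\one-NM$ by $\Out X-\In X$. Each input is a token slot, labelled by its image in $V$. Each negative edge is an edge slot, labelled by its image in $E$.

Let $\nu$ be the uniform measure of total mass $n$ on the switches of a shape. By regularity, prescribing the image of one vertex leaves mass $1$. The edges can then be generated outwards from that vertex, each as a uniformly random ordered edge through its point of attachment. As $H$ is simple, \emph{a newly generated edge contains a prescribed new vertex with probability at most $1/D$.}

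Suppose that we multiply $\nu$ by $\prod_xf_x(g(x))$, where each vertex $x$ of the shape has a step function $f_x$ of average $1$. Summing out edges from the leaves inwards, Lemma \ref{lem:partition} shows that
\begin{equation}\label{eq:peel}
\text{the switches with $g(x)=v$ have total weight }(1+O(\omega))f_x(v).
\end{equation}

{\bf Weights.} Each time a shape is used, each of its negative edges is assigned its own group $S$. The supply of that slot is $z^S$, and its random vector is $X^S$. Let $\hat\nu$ be $\nu$ multiplied by $\one_S(g(x))/p$ for every vertex $x$ of every negative edge. Given step functions $\rho_1,\dots,\rho_s$ of common average $q$, and a multiset $\mathcal O$ of tokens, we weight chains and stars by
\[
\mu_g=(1-\gamma)\,q\,\hat\nu_g\prod_{j=1}^s\frac{\rho_j(g_j)}q
\qquad\text{and}\qquad
\sigma_g=\tfrac12\,\hat\nu_g\,\mathcal O(g_1).
\]
Here $g_j$ is the image of the $j$th input, and the token supplies are the $\rho_j$ and $\mathcal O$.

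Write $\mu=B_j\rho_j$ and $\sigma=B\mathcal O$. Column $u$ of $B_j$ is supported on the switches with $g_j=u$, and is given by the formula for $\mu_g$ without the factor $\rho_j(u)$. The matrix $B$ is defined in the same way. By \eqref{eq:peel}, their column sums are $1-\gamma+O(\omega)$ and $1/2+O(\omega)$. In particular, single token slots contribute nothing to $\Phi$. Let $\Out_y$ record only the image of the output $y$.

\begin{claim}\label{cl:test}
The matrices $\Out_yB_j$ and $\Out_yB$ are tests.
\end{claim}

\begin{proof}
Let $x$ be the joint, in the edge containing $y$, that separates $y$ from the input in question. Let $K'(w,u)$ be the weight in column $u$ of the switches with $g(x)=w$. The weights have product form, so the conditional probability $K(v,w)$ that $g(y)=v$, given $g(x)=w$, does not depend on $u$. Thus the matrix equals $KK'$. Both factors are bounded, and their entries are $\tO(1/D)$ by simplicity and \eqref{eq:peel}.
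\end{proof}

We call the matrices $\Out_yB$ \emph{star tests}. For them, $K'$ agrees entrywise with some $Q/2$ up to a factor $1+O(\omega)$. So Lemma \ref{lem:partition} gives
\begin{equation}\label{eq:xi}
\|A\xi_\pm\|_1\le\tO(n/D)\qquad\text{for every star test }A.
\end{equation}

The next lemma is where the length of the chain is used.

\begin{lemma}\label{lem:chain}
Let $q_*\le q\le O(\delta_0)$. Then $\Phi(\mu)\le\tO(\tau n)$. Moreover, for every set $J$ of at least two token slots, all labels $a$, every output $y$ and every $v\in V$,
\begin{equation}\label{eq:output}
\mu\big(g_J=a,\ g(y)=v\big)\le\tO(\tau^2/q)\,\rho_J(a).
\end{equation}
\end{lemma}

\begin{proof}
Let $\Lambda=Dq^{k-2}$. Then $\Lambda^\ell\ge D\ge1/q$ and $q/\Lambda\le\tau$. If $J$ has $j_1$ token slots and $j_2$ edge slots, then
\[
r_J(a)\le\tO(q)\cdot q^{-j_1}D^{j_2}\,\nu(g_J=a).
\]
We generate the chain outwards from a root and charge the last three factors to its edges. A negative edge in $J$ costs $D\cdot D^{-1}=1$. A positive edge with $j\ge1$ prescribed new inputs costs $1/(Dq^j)$. This is at most $1/\Lambda$, unless it is an end edge and $j=k-1$. We call such an edge \emph{full}; it costs $1/(q\Lambda)$. An edge with no slot in $J$ is \emph{free} and costs $1$.

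Suppose that a free edge lies between the root and a full edge, and take the one closest to the full edge. The labels determine the full edge. Working inwards, by simplicity they determine each further edge before the free one, up to $O(1)$ choices. So the outer joint of the free edge has $O(1)$ possible images, and the free edge costs only $O(1/D)$. The full edge and the free edge then cost $O(1/(qD\Lambda))=O(1/\Lambda)$ together.

If $J$ contains an edge slot, take the root in that edge; it has $O(1)$ possible images. Each side of the chain costs $O(1)$, unless it has a full edge and no free edge. Such a side costs at most $1/(q\Lambda^c)$, where $c\ge1$ is its number of positive edges. According as there are zero, one or two such sides, $r_J(a)$ is at most $\tO(q)$, $\tO(1/\Lambda)$ or $\tO(1/(q\Lambda^{\ell+1}))\le\tO(1/\Lambda)$.

If $J$ consists of at least two token slots, take one of them as the root. This cancels the leading factor $q$. All negative edges are free, and there are at least two of them. So every positive edge with a prescribed new input costs $O(1/\Lambda)$, and $r_J(a)\le\tO(1/\Lambda)$. Hence $\Phi(\mu)\le\tO(qn(q+1/\Lambda))\le\tO(\tau n)$.

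For \eqref{eq:output}, take $y$ as the root. We must show that the total cost is $O(\tau^2/q^2)$. If $J$ meets two positive edges, the cost is $O(\Lambda^{-2})$, which suffices. If it meets a single edge that is full, the cost is $O(1/(qD\Lambda))\le O(\tau/(Dq^2))$. If it meets a single edge that is not full, then $k\ge4$, and the cost is at most $1/\Lambda=q^{4-k}/(Dq^2)\le\tau^2/q^2$.
\end{proof}

Let $P(u,v)=1/((k-1)D)$ if $u\ne v$ lie in a common edge, and $P(u,v)=0$ otherwise.

\begin{lemma}\label{lem:star}
$\Phi(\sigma)\le\tO\big(\|P\mathcal O\|_2^2+\|\mathcal O\|_2^2/D\big)$.
\end{lemma}

\begin{proof}
For a single edge slot with label $e$, we have $\sigma(e)\le\tO(1/D)\sum_{w\in e}(P\mathcal O)(w)$, and the supply is at least $1/D$. This gives the first term.

Now let $|J|\ge2$, with $j$ edge slots. The labels $a$ determine the positive edge, and hence the input $u$, up to $O(1)$ choices. So $\sigma(a)^2\le O(1)\sum_u\sigma(a,u)^2$, where $\sigma(a,u)$ counts only the switches with input $u$. We have $\sigma(a,u)\le\tO(\mathcal O(u)D^{-1-j})$, $\rho_J(a)\ge D^{-j}$ and $\sum_a\sigma(a,u)\le\mathcal O(u)$. This gives the second term.
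\end{proof}

\subsection{The rounds}

We describe the $+$ process; the other one is symmetric. It has $s$ workers. For each worker and each round $0,\dots,T$, we reserve $\ell+k-1$ negative groups for the edge slots of a chain and a star. No group is reserved twice.

At the start of round $t$, worker $i$ has a \emph{pool} $\mathcal O_i^t$ of tokens. It also holds a multiset $U^t_{ij}$ of \emph{fresh} tokens from each worker $j$, with $U^0_{ij}=0$.

{\bf Targets.} These multisets will track deterministic step functions $o_i^t$ and $\rho_j^t$, whose averages $a_t$ and $q_t$ do not depend on the worker. Put $o_i^0=\delta_0(1+\chi)/(2s)$ and $\rho_j^0=0$, and
\begin{align*}
o_i^{t+1}&=\tfrac12o_i^t+\gamma\sum_j\rho_j^t,\\
s\rho_i^{t+1}&=(1-\gamma)(k-2)\,q_t\sum_{S\text{ chain}}\one_S/p\ +\ \tfrac12(k-1)\,a_t\sum_{S\text{ star}}\one_S/p .
\end{align*}
The last two sums are over the groups reserved for worker $i$ in round $t$. Thus
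\[
a_{t+1}=\frac{a_t}2+\gamma sq_t,\qquad q_{t+1}=(1-\gamma)\Big(1-\frac ks\Big)q_t+\frac{(k-1)^2}{2s}a_t .
\]
By the choice of $\gamma$, the quantity $q_t+k^2a_t/s$ shrinks by a constant factor in each round. In particular $q_t,a_t=O(\delta_0)$. We stop at the first $t\ge1$ with $q_t<q_*$. This happens by a time $T=O(\log D)$ that can be fixed in advance. At that time $a_t=O(q_*)$ as well, since $a_t=O(q_t)$ for $t\ge1$.

{\bf Tests.} Let $\mathcal A$ consist of all star tests, all matrices $\Out_yB_j$, and all products $A\,\In\,B_j$ with $A$ a star test, over all workers and rounds. These are $\tO(1)$ tests, and they depend only on the partition.

{\bf Initial pools.} Define
\[
\phi_\pm(v)=\frac{1\pm\chi(v)}2\ \pm\ \frac{3\cdot\one[\chi(v)=0]}{2D\,\E L_v}\sum_{e\ni v}\ \sum_{x\in e\setminus\{v\}}\chi(x).
\]
The second term is $O(\omega/\delta_0)$, so $\phi_+$ and $\phi_-$ are non-negative and sum to $1$. By construction,
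\begin{equation}\label{eq:share}
\phi_\pm(v)\,\E L_v=\delta_0(1\pm\chi(v))/2+\xi_\pm(v)+O(\omega\delta_0).
\end{equation}
The tests used for the first matching are $A\diag(\phi_\pm)N$, for all star tests $A$ of both processes.

We assign a token at $v$ to each pool of the $\pm$ process with probability $\phi_\pm(v)/s$. We do this separately in each group, by Lemma \ref{lem:tests}, preserving the sum of the variables of each token and applying the star tests to each pool. An unassigned token has at least two alive variables, so the lemma applies. Combining it with Theorem \ref{thm:nibble}, the bound on $L_-$, \eqref{eq:xi} and \eqref{eq:share}, we get
\begin{equation}\label{eq:start}
\E\|A(\mathcal O_i^0-o_i^0)\|_1\le\tO(\tau n)\qquad\text{for every star test }A.
\end{equation}
The initial pools of the $+$ process are independent of the vectors $X^S$ of the negative groups.

{\bf Round $t$ for worker $i$.}
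\begin{enumerate}
\item Form the chain weights $\mu$ from the $\rho^t_j$, and sample the token slots with the $U^t_{ij}$ to get $\mu'$. (In round $0$ take $\mu=\mu'=0$.) Form the star weights $\sigma$ from $\mathcal O^t_i$.
\item Apply Lemma \ref{lem:execute} to $\mu'$ and to $\sigma$, and execute the resulting switches $X$ and $\tilde X$. The tests are the members of $\mathcal A$, applied to the inputs and to the outputs of each tag.
\item Set $\mathcal O_i^{t+1}=\big(\mathcal O_i^t+\sum_jU^t_{ij}-\In X-\In\tilde X\big)_+$.
\item For each tag $h$, let $Y_h$ be the multiset of outputs of the executed switches with that tag. Use Lemma \ref{lem:reset} to turn it into a multiset $U^{t+1}_{hi}$ with mean $\rho_i^{t+1}$.
\end{enumerate}

Steps 2 and 4 are carried out conditionally on the history of this process before round $t$. Given that history, the workers are independent, since each uses only its own previously unseen vectors $X^S$ and its own random choices. So for each $h$, the vectors $U^{t+1}_{h1},\dots,U^{t+1}_{hs}$ are conditionally independent and sub-isotropic, with exactly the target means. This is what the sampling in the next round requires. By the last sentence of Lemma \ref{lem:execute}, their sub-isotropy parameter does not grow with $t$.

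\subsection{Bounding the errors}

\begin{claim}\label{cl:W}
In every application of Lemma \ref{lem:execute}, $\E W\le\tO(\tau n)$. Also $\E\|\mathcal O_i^t\|_1\le\tO(\delta_0n)$.
\end{claim}

\begin{proof}
For chains, use Lemmas \ref{lem:sample} and \ref{lem:chain}. For stars, note that a pool is coordinatewise at most the sum of $L_+$ and $\tO(1)$ fresh multisets. Each fresh multiset $U$ has a mean with entries $\tO(\delta_0)$. So $\E\|U\|_1=\tO(\delta_0n)$ and $\E\|U\|_2^2=\tO(n)$, and by \eqref{eq:once}, $\E\|PU\|_2^2=\tO(\delta_0^2n+n/D)$.

The same bounds hold for $L_+$. For the last one, $L_+=L+L_-\le\one$ gives $\|PL_+\|_2^2\le2\|PL\|_2^2+2\|L_-\|_1$, and we apply \eqref{eq:once} with $K=PN$. Now use Lemma \ref{lem:star} and \eqref{eq:small}.
\end{proof}

Let $\eta$ be the maximum of $\E\|A(U^t_{ij}-\rho_j^t)\|_1$ over all $t,i,j$ and $A\in\mathcal A$. It is finite, and we will show that it is $\tO(\tau n)$. The hidden factors below are uniform in $t$.

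\begin{claim}\label{cl:mean}
For every worker, every round and every star test $A$,
\[
\E\|\Out(\mu'-\mu)\|_1\le\tO(\tau n+\eta)\qquad\text{and}\qquad\E\|A\,\In(\mu'-\mu)\|_1\le\tO(\tau n+\eta).
\]
\end{claim}

\begin{proof}
Write $\mu'-\mu=\sum_{J\ne\emptyset}\mu^J$. For $J=\{j\}$ we have $\mu^J=B_j(U^t_{ij}-\rho^t_j)$. By the choice of $\mathcal A$, this term contributes $O(\eta)$ to both expressions.

Let $|J|\ge2$. By \eqref{eq:tensor} and \eqref{eq:output},
\[
\E\,(\Out_y\mu^J)(v)^2\le\tO(\tau^2/q_t)\cdot\mu(g(y)=v)=\tO(\tau^2),
\]
so $\E\|\Out\,\mu^J\|_1=\tO(\tau n)$. Also \eqref{eq:tensor} gives $\E\|A\,\In\,\mu^J\|_2^2\le\tO(\Phi(\mu)/D)$, and we finish with \eqref{eq:cs} and Lemma \ref{lem:chain}.
\end{proof}

\begin{claim}\label{cl:pool}
For every pool and every star test $A$, we have $\E\|A(\mathcal O_i^t-o_i^t)\|_1\le\tO(\tau n+\eta)$.
\end{claim}

\begin{proof}
Before the positive part is taken in step 3, $\mathcal O_i^{t+1}-o_i^{t+1}$ equals
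\begin{align*}
\tfrac12(\mathcal O_i^t-o_i^t)&+\sum_j(U^t_{ij}-\rho_j^t)-\In(X-\mu')-\In(\tilde X-\sigma)-\In(\mu'-\mu)\\
&+\big(\tfrac12\mathcal O_i^t-\In\,\sigma\big)+\Big((1-\gamma)\sum_j\rho_j^t-\In\,\mu\Big).
\end{align*}
Apply $A$ and take expected $\ell_1$ norms. The second term gives $O(\eta)$. The next two give $\tO(\tau n)$ by Lemma \ref{lem:execute} and Claim \ref{cl:W}, and the fifth is covered by Claim \ref{cl:mean}. The two terms on the last line have expected $\ell_1$ norm $\tO(\omega\delta_0n)$ by \eqref{eq:peel}. Taking the positive part changes the vector by at most the overuse. So each round adds at most $\tO(\tau n+\eta)$ to half the previous error, and the claim follows from \eqref{eq:start}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The conditional mean of $Y_h$ in step 4 is $(\Out\,\mu'+\Out B\mathcal O_i^t)/s$. By \eqref{eq:peel}, the vector $(\Out\,\mu+\Out Bo_i^t)/s$ equals $\rho_i^{t+1}$ up to a factor $1+O(\omega)$ in each coordinate. By Claims \ref{cl:mean} and \ref{cl:pool}, the distance $d$ in Lemma \ref{lem:reset} therefore satisfies $\E d\le\tO(\tau n+\eta)$. Lemmas \ref{lem:reset} and \ref{lem:execute} and Jensen's inequality now give
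\[
\eta\le\tO(\tau n)+\tO\Big(\sqrt{(n/D)(\tau n+\eta)}\Big).
\]
Since $1/D\le\tau$, this implies $\eta=\tO(\tau n)$.

Now run both processes. The difference between $\one-NM$ and the vector of all tokens is initially $-L_-$. It changes only when positive parts are taken in step 3 and when means are adjusted in step 4. So its expected $\ell_1$ norm at the end is $\tO(\tau n)$. Each group serves a single edge slot, so $\|M_-\|_1$ is at most the total overuse, which also has expectation $\tO(\tau n)$.

It remains to count the final tokens. The expected number of fresh tokens is $\tO(q_*n)$. A star test $A$ is non-negative with column sums $1/2+O(\omega)$, so
\[
\|\mathcal O_i^t\|_1\le3\|A(\mathcal O_i^t-o_i^t)\|_1+3\|o_i^t\|_1 .
\]
By Claim \ref{cl:pool}, this also has expectation $\tO(q_*n)$. This proves \eqref{eq:goal}. As $q_*\le\tau D^{\eps/2}$, the theorem follows.
\end{proof}

\section{Concluding Remarks}

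For $k=3$, all errors in the proof total $\tO(n/D)$, and the factor $D^\eps$ comes only from keeping $\ell$ constant. We have not shown that it can be replaced by a power of $\log D$. For $k\ge4$ we do not know whether the exponent $1/(k-2)$ is optimal. It is the point at which alternating chains stop branching, so going further would need a different kind of switch.

{\small
\begin{thebibliography}{99}
\bibitem{AKS97} N.~Alon, J.~H.~Kim and J.~Spencer. Nearly perfect matchings in regular simple hypergraphs. \emph{Israel J. Math.} 100 (1997), 171--187.
\bibitem{Ban19} N.~Bansal. On a generalization of iterated and randomized rounding. \emph{STOC} 2019.
\bibitem{BG17} N.~Bansal and S.~Garg. Algorithmic discrepancy beyond partial coloring. \emph{STOC} 2017.
\bibitem{BF81} J.~Beck and T.~Fiala. ``Integer-making'' theorems. \emph{Discrete Appl. Math.} 3 (1981), 1--8.
\bibitem{FR85} P.~Frankl and V.~R\"odl. Near perfect coverings in graphs and hypergraphs. \emph{European J. Combin.} 6 (1985), 317--326.
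\bibitem{GK25} S.~Gould and T.~Kelly. Advancing the R\"odl nibble: new bounds on matchings and the list chromatic index of hypergraphs. arXiv:2511.11375, 2025.
\bibitem{HS08} P.~Hatami and P.~W.~Shor. A lower bound for the length of a partial transversal in a Latin square. \emph{J. Combin. Theory Ser. A} 115 (2008).
\bibitem{Joh96} A.~Johansson. Asymptotic choice number for triangle free graphs. DIMACS technical report, 1996.
\bibitem{KKMO23} D.~Y.~Kang, D.~K\"uhn, A.~Methuku and D.~Osthus. New bounds on the size of nearly perfect matchings in almost regular hypergraphs. \emph{J. London Math. Soc.} 108 (2023).
\bibitem{KPSY22} P.~Keevash, A.~Pokrovskiy, B.~Sudakov and L.~Yepremyan. New bounds for Ryser's conjecture and related problems. \emph{Trans. Amer. Math. Soc. Ser. B} 9 (2022).
\bibitem{KR98} A.~V.~Kostochka and V.~R\"odl. Partial Steiner systems and matchings in hypergraphs. \emph{Random Structures Algorithms} 13 (1998).
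\bibitem{Lar19} K.~G.~Larsen. Constructive discrepancy minimization with hereditary L2 guarantees. \emph{STACS} 2019.
\bibitem{Mon23} R.~Montgomery. A proof of the Ryser--Brualdi--Stein conjecture for large even $n$. arXiv:2310.19779, 2023.
\bibitem{MT10} R.~A.~Moser and G.~Tardos. A constructive proof of the general Lov\'asz local lemma. \emph{J. ACM} 57 (2010).
\bibitem{PS89} N.~Pippenger and J.~Spencer. Asymptotic behavior of the chromatic index for hypergraphs. \emph{J. Combin. Theory Ser. A} 51 (1989), 24--42.
\bibitem{Rod85} V.~R\"odl. On a packing and covering problem. \emph{European J. Combin.} 6 (1985), 69--78.
\bibitem{Vu00} V.~H.~Vu. New bounds on nearly perfect matchings in hypergraphs: higher codegrees do help. \emph{Random Structures Algorithms} 17 (2000).
\end{thebibliography}
}

\appendix
\section{Appendix}
\subsection{Tight example for $k=3$}\label{a:tight}

Let $D$ be a multiple of $3$. Then $2D+1\equiv1\pmod 6$, so there is a Steiner triple system on $2D+1$ points. It is simple and $D$-regular, and its order is not divisible by $3$. In a disjoint union of such systems, every matching therefore misses at least $n/(2D+1)$ vertices.

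\end{document}
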